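\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\tth}{\tilde{\theta}}

\title[Persistence of invariant curves for PWIs]{Persistence of invariant curves for Piecewise Isometries in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

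\begin{document}

\begin{abstract}
We prove a KAM-type theorem for piecewise isometries. When the symmetric exchange of four strips is perturbed by small rotations, invariant curves survive for a proportion of the parameters which tends to one. They carry minimal interval exchanges and contain no line segment or circle arc. We also prove that such curves accumulate on the baseline of almost every four-atom translated cone exchange with small angles, as predicted numerically by Ashwin, Goetz, Peres and Rodrigues.
\end{abstract}

\maketitle

\section{Introduction}

An \textit{interval exchange transformation (IET)} cuts an interval into finitely many pieces and reorders them by translations. We deal with the symmetric exchange of four intervals. Given $\lambda\in\R_+^4$, let $x_0<\dots<x_4=-x_0$ satisfy $x_j-x_{j-1}=\lambda_j$, put $I=[x_0,x_4)$ and $I_j=[x_{j-1},x_j)$, and set
$$f_\lambda(x)=x-x_{j-1}-x_j,\qquad x\in I_j .$$
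The suspensions of $f_\lambda$ are translation surfaces of genus two with one singularity.

A \textit{piecewise isometry (PWI)} is a map $T$, defined on a union $X\subset\C$ of disjoint convex \textit{atoms} $X_j$, which agrees on $X_j$ with an isometry $T_j(z)=e^{i\theta_j}z+\eta_j$. The vector $\theta$ is its \textit{rotation vector}. Following \cite{AGPR}, an \textit{embedding} of $f_\lambda$ into $T$ is a homeomorphism $\gamma$ from $I$ onto a subset of $X$ such that $\gamma(I_j)\subset X_j$ and $\gamma\circ f_\lambda=T\circ\gamma$. It is \textit{non-trivial} if its image is not a finite union of line segments or circle arcs.\\

Ashwin and Goetz \cite{AG1} observed numerically that a PWI foliated by invariant curves breaks up, under a small change of its angles, into periodic islands separated by non-smooth invariant curves. This resembles the picture given by KAM theory, but the maps are discontinuous and that theory does not apply. Ashwin, Goetz, Peres and Rodrigues \cite{AGPR} proved that a $2$-PWI carries no non-trivially embedded minimal $2$-IET, and that a $3$-PWI carries at most one such $3$-IET with a given permutation. They introduced a family with four atoms in which non-trivial curves appear to accumulate on an invariant segment, the baseline. Invariant curves have been constructed in explicit maps, for one rational rotation vector in \cite{AG2} and for two equal cone angles in \cite{CAR}. These curves are polygonal.

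The first non-trivial embeddings are due to Peres and Rodrigues \cite{PR2}. They start from a typical IET of genus at least two, take $\theta$ in its stable Oseledets space, construct a curve, and then fit a PWI around it. This leaves open the question raised by the experiments, in which the PWI is given first. Do invariant curves exist for a substantial set of perturbations? As far as we know, they have not been shown to exist for a set of rotation vectors of positive measure in either of the families below.\\

Our first family is the following. Let $\theta\in\R^4$ be small and non-zero and let $\ell\in\R_+^4$ satisfy
\begin{equation}\label{flux}
\sum_{j=1}^4\ell_j\sin(\theta_j/2)=0 .
\end{equation}
Put $R(z)=-\bar z$. By \eqref{flux} there is a polygonal line $z_0,\dots,z_4$ with $z_j-z_{j-1}=\ell_je^{-i\theta_j/2}$ and $z_4=Rz_0$. Let $R_j$ be the reflection exchanging $z_{j-1}$ and $z_j$. The map $RR_4R_3R_2R_1$ fixes $z_0$, so it is the reflection in a line $L_0$. The five lines $L_0$ and $L_j=R_jL_{j-1}$ are nearly vertical. If $z_0$ slides along $L_0$ then $z_j$ slides along $L_j$. We let $X_j$ be the set swept out by the side $[z_{j-1},z_j)$ for as long as no side collapses, and define
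$$T_{\theta,\ell}(z)=T_j(z)=RR_j(z),\qquad z\in X_j .$$
This PWI has rotation vector $\theta$. It cuts the strip between $L_0$ and $L_4$ along $L_1,L_2,L_3$ and reassembles the pieces in reverse order. Any five nearly parallel lines define a map of this kind, with $RR_4R_3R_2R_1$ a glide reflection. The only condition we have imposed is that the glide vanishes. This is the connecting equation of \cite{AGPR}, which is necessary for an embedding to exist, and it plays the role of exactness in KAM theory.

Let $\one=(1,1,1,1)$ and $\Delta=\{\lambda\in\R_+^4:\one\cdot\lambda=1\}$. Fix any $v\in\R^4\setminus\R\one$. For $\lambda\in\Delta$ and small $\varepsilon>0$ let $T^\varepsilon_\lambda=T_{\theta,\ell}$, where
$$\theta=\varepsilon\,(v-(v\cdot\lambda)\one),\qquad \ell_j=\lambda_j\,\frac{\theta_j/2}{\sin(\theta_j/2)} .$$
As $\varepsilon\to0$ this map tends to the integrable map $x+iy\mapsto f_\lambda(x)+iy$.

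\begin{thma}\label{TA}
For every $\delta>0$ there are sets $\Delta_\varepsilon\subset\Delta$, with $\mathrm{Leb}(\Delta\setminus\Delta_\varepsilon)\to0$ as $\varepsilon\to0$, such that for all $\lambda\in\Delta_\varepsilon$ there is an embedding of a minimal IET $f_\mu$, with $|\mu-\lambda|<\delta$, into $T^\varepsilon_\lambda$. Its image joins $L_0$ to $L_4$, is crossed by no orbit, and contains no line segment or circle arc.
\end{thma}

Our second family is the one from \cite{AGPR}. Given $\alpha_1,\alpha_2,\rho>0$ put $\beta=(\pi-\alpha_1-\alpha_2)/2$. The \textit{translated cone exchange} with these parameters is the map of the closed upper half plane given by
$$F(z)=\begin{cases}
z+\rho, & \pi-\beta<\arg z\le\pi,\\
e^{-i\alpha_1}z+\rho-1, & \beta+\alpha_1<\arg z\le\pi-\beta,\\
e^{i\alpha_2}z+\rho-1, & \beta<\arg z\le\beta+\alpha_1,\\
z-1, & 0\le\arg z\le\beta .
\end{cases}$$
Its \textit{baseline} is the segment $[-1,\rho]$.

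\begin{thma}\label{TB}
For every $\Lambda>1$ there is $\varepsilon>0$ such that the following holds for almost every $(\alpha_1,\alpha_2,\rho)$ with $\alpha_1,\alpha_2<\varepsilon$ and $\Lambda^{-1}\le\alpha_1/\alpha_2\le\Lambda$. There is a sequence of non-trivial embeddings of minimal $4$-IETs into $F$ whose images lie in the open half plane and converge to the baseline. Each of them bounds from above a compact invariant region adjacent to the baseline.
\end{thma}

For these parameters Theorem \ref{TB} confirms the prediction of \cite{AGPR}, taken up again in \cite{PR1}. It also answers the question studied in \cite{CAR}, whether the maximal invariant set contains a neighbourhood of the baseline. We do not treat large angles, individual parameters such as the golden mean used in the simulations, or higher genus. Unlike those of \cite{PR2}, our embeddings are not claimed to be isometric.

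To prove these results we note that a single PWI determines a whole line of length vectors, one for each position of $z_0$. A point of this line gives an invariant curve if the rotation vector stays small under renormalization. Typically it grows exponentially, so we have to show that the line meets a thin fractal set. We first prove that this set is large enough, whatever the arithmetic nature of $\theta$. The key fact is that in genus two the inverse square of the Hodge norm of $\theta$ is a harmonic function on a Teichm\"uller disc. This follows from the splitting of the period matrix used by McMullen \cite{Mc}, and our use of it was suggested by the work of Ahern and Clark on inner functions \cite{AC}. We then show that the lines meeting the fractal set have positive measure. Here we adapt the transversality method (see \cite{PS}) to a situation where the admissible symbolic sequences depend sensitively on the parameter. Two zero-one laws finish the proofs.

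Section 2 contains background on IETs and translation surfaces. In Section 3 we build invariant curves from renormalization sequences with small angles, and in Section 4 we show that there are many such sequences. Section 5 contains the transversality argument and the proofs of Theorems \ref{TA} and \ref{TB}.

\section{Interval exchange transformations}

In this section we describe the induction scheme and list the results on translation surfaces which we need. A general reference is \cite{Vi}. Norms on $\R^4$ are Euclidean, and $\lesssim$, $\gtrsim$, $\asymp$ denote inequalities up to positive constants. A vector is \textit{mixed} if it has a positive and a negative entry. Its \textit{reversal} has the same entries in the opposite order.

\subsection{Central induction}
The \textit{vertices} of a vector $\lambda\in\R^4$ are the numbers $x_0,\dots,x_4=-x_0$ with $x_j-x_{j-1}=\lambda_j$. Put $(\Omega\lambda)_j=x_{j-1}+x_j$ and
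$$\omega(\lambda,\tau)=\Omega\lambda\cdot\tau=\sum_{i<j}(\lambda_i\tau_j-\lambda_j\tau_i).$$
For a rotation vector $\theta$ we write $\tth=\Omega^{-1}\theta$, so that $\omega(\tth,\tau)=\theta\cdot\tau$.

We use a variant of Rauzy induction which keeps the permutation symmetric. A different induction adapted to this symmetry is given in \cite{FZ}. Let $\lambda\in\R_+^4$, suppose $d=\lambda_4-\lambda_1>0$, and let $k\geq0$ be an integer with $kd<\lambda_1<(k+1)d$. The first return map of $f_\lambda$ to $I'=[x_1,-x_1)$ is $f_{\lambda'}$, where
$$\lambda'=(\lambda_2,\ \lambda_3,\ \lambda_1-kd,\ (k+1)d-\lambda_1).$$
The four new intervals have itineraries $2$, $3$, $4(14)^{k+1}$ and $4(14)^k$. Thus $\lambda=A_k\lambda'$, with
$$A_k=\begin{pmatrix}0&0&k+1&k\\1&0&0&0\\0&1&0&0\\0&0&k+2&k+1\end{pmatrix}.$$
If $\lambda_1>\lambda_4$ we use the mirror image of this construction, whose matrix is $A_k$ conjugated by reversal. We call these operations \textit{moves}.

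A \textit{word} $w$ is a finite sequence of moves. We write $B_w$ for the product of their matrices, which is unimodular and preserves $\omega$, and $C_w=B_w\R_+^4$. Two cones $C_w$ are disjoint unless one word is a prefix of the other. An \textit{antichain} is a set of words with disjoint cones. The vectors $\theta^w=B_w^T\theta$ are the \textit{descendants} of $\theta$, and $\Omega^{-1}\theta^w=B_w^{-1}\tth$. For a single move,
\begin{equation}\label{move}
A_k^T\theta=(\theta_2,\ \theta_3,\ \theta_4+(k+1)\psi,\ \theta_4+k\psi),\qquad\psi=\theta_1+\theta_4 .
\end{equation}

We call $\lambda$ \textit{regular} if $f_\lambda$ is uniquely ergodic and satisfies Keane's condition. Then the induction never stops, all entries of the matrices tend to infinity, and the cones shrink to the ray through $\lambda$. A word is \textit{proper} if $B_w$ is positive and no non-zero vector of $\overline{C_w}$ has a vertex at $0$. All long words of a regular $\lambda$ are proper, and so is any word with a proper prefix.

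\subsection{Suspensions}
Let $\cT$ be the open cone of all $\tau\in\R^4$ such that $\Omega\tau$ is positive and the vertices $a_j$ of $\tau$ satisfy $a_1,a_2,a_3>0$. For $\lambda\in\R_+^4$ and $\tau\in\cT$, the zippered rectangle construction \cite{Ve} gives a surface $S(\lambda,\tau)$ in the stratum $\cH(2)$, of area $\omega(\tau,\lambda)$. It consists of rectangles of height $(\Omega\tau)_j$ over the intervals $I_j$, with the singularity at signed height $a_j$ above $x_j$. This identifies the cohomology with $\R^4$, the intersection form with $\pm\omega$, and the class of the holomorphic form with $\lambda+i\tau$. We mark the midpoint of $I$, which is a Weierstrass point.

Let $\cH$ be the space of unit area surfaces in $\cH(2)$ with a marked regular Weierstrass point. A \textit{section} of a marked surface $Y$, with \textit{data} $(\lambda,\tau)$, is a horizontal segment $J$ centred at the marked point such that $(Y,J)$ is isomorphic to $(S(\lambda,\tau),I)$. A section persists on nearby surfaces.

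\begin{lemma}\label{Lsection}
For every word, $B_w^{-1}\cT\subset\cT$. A surface without vertical saddle connections has a section. If $S(\lambda,\tau)$ is such a surface, its sections contained in $I$ are exactly the intervals given by the induction, and their data are $(B_w^{-1}\lambda,B_w^{-1}\tau)$ with $\lambda\in C_w$.
\end{lemma}

\begin{proof}
The vertices of $A_k^{-1}\tau$ are $a_1$, $a_2$, $a_3$, $(a_3+a_4)+a_1+k(a_1+a_3)$ and $-a_1$. This gives the first claim and shows that induced intervals are sections.

Next take a short horizontal segment centred at the marked point. Let $J$ be the smallest centred segment containing its first intersections with the six vertical separatrices. The return map $f$ to $J$ exchanges four intervals. The hyperelliptic involution shows that $-f$ is an involution, whose fixed points correspond to the four unmarked regular Weierstrass points. Each interval contains at most one of them, so $-f$ flips each interval in place. Hence $J$ is a section.

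Finally, the separatrices first meet the interior of $I$ at $\pm x_1,\pm x_2,\pm x_3$, and these points lie in $\overline{I'}$. Each endpoint of a section is joined to the singularity by a vertical segment which avoids the interior of that section. So a section strictly contained in $I$ is contained in $I'$. Iterating gives the last claim.
\end{proof}

Let $\Theta$ be the set of mixed $\theta$ such that $\theta\cdot\tau=0$ for some $\tau\in\cT$. It is an open cone, invariant under reversal, and every mixed descendant of a vector of $\Theta$ lies in $\Theta$. Taking $a_0=0$ gives $\theta\cdot\tau=\sum_{j=1}^3(\theta_j-\theta_{j+1})a_j$, so $\Theta$ contains all mixed vectors whose entries are not monotone. If $\theta\in\Theta$ then $\tth\cdot\Omega\tau=0$, so $\tth$ is mixed. Moreover regular vectors are dense in $\theta^\perp\cap\R_+^4$, by the theorem of Kerckhoff, Masur and Smillie \cite{KMS} applied to the lines $\lambda+\R\tau$.

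\subsection{Teichm\"uller discs}
For $Y\in\cH$ let $Y_{\xi,t}$ be its image under $(x,y)\mapsto(e^t(x+\xi y),e^{-t}y)$. Then $(Y_{\xi,t})_{\xi',t'}=Y_{\xi+e^{-2t}\xi',t+t'}$. We measure saddle connections in the maximum norm. Let $\sys(Y)$ be the minimum of $1$ and the length of the shortest one, and let $n(Y)$ be the number of those of length at most $1$. Let $H^0(Y)\subset H^1(Y,\R)$ be the plane which is symplectically orthogonal to the real and imaginary parts of the holomorphic form. We use four facts.

\smallskip
(T1) \textit{For every $\eta>0$ there is a compact set $\cB_\eta\subset\cH$ such that, whenever $\sys(Y)\ge e^{-t}$, we have $Y_{\xi,t}\in\cB_\eta$ for all $\xi\in[0,1]$ outside a set of measure $\eta$.} This follows from the non-divergence estimate of Minsky and Weiss \cite[Theorem 6.3]{MW}. We fix $\cB=\cB_{1/100}$.

\smallskip
(T2) \textit{For every large enough compact $\cB'\subset\cH$ there is $\eta>0$ such that, for $Y\in\cB'$ and integers $T\ge0$, the integral of $n(Y_{\xi,T})$ over $\{\xi\in[-1,1]:Y_{\xi,t}\notin\cB'\text{ for }t=1,\dots,T\}$ is $\lesssim e^{-\eta T}$.} Indeed this set has exponentially small measure by Athreya \cite[Theorem 1.1]{At}, and $n(Y_{\cdot,T})$ is bounded in $L^{3/2}$ by Eskin and Masur \cite[Theorems 5.1 and 5.2]{EMa}. Those theorems concern expanded circles, which stay at bounded distance from our expanded horocycle arcs.

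\smallskip
(T3) \textit{If $N(\xi,t)$ is the Hodge norm on $Y_{\xi,t}$ of a fixed non-zero class in $H^0(Y)$, then}
$$u(\xi+ie^{-2t})=N(\xi,t)^{-2}$$
\textit{is a positive harmonic function on the upper half plane.} Indeed $H^0$ carries a variation of Hodge structure of rank two over the Teichm\"uller disc, and $u$ is the imaginary part of its period map in a symplectic basis containing the given class (see \cite{Mc}). In particular $N(\xi,t)\lesssim e^tN(0,0)$ and $\int_0^1N(\xi,t)^{-2}d\xi\lesssim N(0,0)^{-2}$, for $|\xi|\le1$ and $t\geq0$.

\smallskip
(T4) \textit{Let $G(\xi,t)\ge1$ be the norm of the identity map of $H^0(Y)$, from the Hodge norm of $Y$ to that of $Y_{\xi,t}$. For every $Y$ and almost every $\xi$ we have $t^{-1}\log G(\xi,t)\to1/3$. For all large $t$ and all $Y\in\cB$ we have $\int_0^1\log G(\xi,t)\,d\xi\le0.35\,t$.} Bainbridge \cite{Ba} proved that the second Lyapunov exponent of every ergodic $SL(2,\R)$-invariant probability measure on $\cH(2)$ equals $1/3$. The first statement then follows from Chaika and Eskin \cite{CE}. For the second, let $Y^n\in\cB$ and $t_n\to\infty$, and average the points $Y^n_{\xi,t}$ over $[0,1]\times[0,t_n]$. These measures are tight by (T1). Their limits are invariant under upper triangular matrices, hence under $SL(2,\R)$ by Eskin and Mirzakhani \cite{EMi}. Subadditivity now bounds the upper limit of $t_n^{-1}\int\log G$ by $1/3$.

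\smallskip
Note that $u$ is never constant, since otherwise the period map would be constant and $G\equiv1$.

\section{Induction for piecewise isometries}

In this section we extend the central induction to the maps $T_{\theta,\ell}$. We then show that an infinite induction sequence with small angles produces an invariant curve. As in \cite{PR2}, the curve is a limit of polygonal lines, but here the angles need not tend to zero.

For small $\theta\neq0$ let $\Pi_\theta$ be the hyperplane \eqref{flux}. The definitions of the introduction extend to all $\ell\in\Pi_\theta$, if $R_j$ is the reflection which fixes the midpoint of the $j$-th side and reverses the direction $e^{-i\theta_j/2}$. The line $L_j$ has direction $ie^{i\varphi_j}$, where $\varphi_{j-1}+\varphi_j=-\theta_j$ and $\varphi_4=-\varphi_0$. Hence sliding $z_0$ a distance $c$ replaces $\ell$ by $\ell+c\,b(\theta)$, where
$$b(\theta)_j=2\sin(\tth_j/2).$$
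Put $V_\theta=\Pi_\theta/\R b(\theta)$, and call the point $[\ell]$ of the projective line of $V_\theta$ the \textit{class} of $\ell$. If $\theta\in\Theta$ then $b(\theta)$ is mixed, so two positive vectors of the same class differ by a slide and a positive scaling. They define the same PWI up to translation and scaling.

Let $A_k(\theta)$ be obtained from $A_k$ by replacing each entry $m$ by $\sin(m\psi/2)/\sin(\psi/2)$, where $\psi=\theta_1+\theta_4$. Its determinant is $1$. Treating mirror moves in the same way and multiplying along a word, with each factor evaluated at the current descendant, we get a matrix $B_w(\theta)$ which is analytic in $\theta$ and satisfies $B_w(0)=B_w$.

A continuous map $\gamma:\overline I\to\C$ is \textit{pinned} if $\gamma(x_j)=z_j$ for all $j$. It is \textit{equivariant} if $\gamma\circ f_\lambda=T_j\circ\gamma$ on each $I_j$.

\begin{lemma}\label{Lind}
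Suppose the descendants of $\theta\ne0$ along $w$ are small. Then $B_w(\theta)$ maps $\Pi_{\theta^w}$ onto $\Pi_\theta$ and $\R b(\theta^w)$ onto $\R b(\theta)$. If $\ell=B_w(\theta)\ell'$, the isometries of $T_{\theta^w,\ell'}$ are, after a vertical translation, the compositions of those of $T_{\theta,\ell}$ along the itineraries of $w$. If $\lambda\in C_w$, every pinned map on the induced interval extends along these itineraries to a pinned map on $\overline I$, which is equivariant if the given map is.
\end{lemma}

\begin{proof}
It is enough to treat the move $A_k$. Let $\ell\in\Pi_\theta$ and $S=T_4T_1$. Consider the isometries $T_j'$ and the points $z'_j$ given by
$$T_2,\ T_3,\ S^{k+1}T_4,\ S^kT_4\qquad\text{and}\qquad z_1,\ z_2,\ z_3,\ T_4^{-1}S^{-k}z_1,\ Rz_1 .$$
Each $RT_j'$ is a palindromic product of an odd number of reflections, so it is a reflection. Since $T_4z_3=z_0$ and $T_1z_0=Rz_1$, it exchanges $z'_{j-1}$ and $z_j'$. So these are the isometries and the polygon of $(A_k^T\theta,\ell')$ for some real vector $\ell'$, which depends linearly on $\ell$.

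Let $\gamma$ be pinned on $\overline{I'}$ and let $d=\lambda_4-\lambda_1$. On $[x_0,x_1]$ the extension is
$$\gamma(x_0+y+md)=S^mT_4\gamma(x_3+y),\qquad 0\le y\le d.$$
It is continuous because $T_4Rz_1=Sz_0$, and it runs from $z_0$ to $z_1$. On $[-x_1,x_4]$ the extension is the image of this arc under $T_1$, which runs from $Rz_1$ to $z_4$. So the extension is pinned, and it inherits equivariance by construction.

Adding up the chords of the pieces over $I_1$, and over $I_4$, gives geometric sums with ratio $e^{i\psi}$, which show that $\ell=A_k(\theta)\ell'$. Both hyperplanes have dimension three, so $A_k(\theta)$ maps one onto the other. Sliding the first polygon leaves all the isometries unchanged, so it slides the second.
\end{proof}

We say a pinned map is \textit{$\eta$-flat} if each arc $\gamma(I_j)$ lies in the rhombus which has diagonal $[z_{j-1},z_j]$ and whose sides make an angle $\eta$ with this diagonal.

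\begin{lemma}\label{Lcurve}
Let $\cG$ be a finite set of proper words and $\cC\subset\R_+^4\cup\{0\}$ a closed cone. The following holds for all small $r>0$. Let $w_1,w_2,\ldots\in\cG$ and $\theta_n=\theta^{w_1\cdots w_n}$, with $|\theta_n|<r$ for $n\geq0$ and $\theta_n\in\Theta$ for $n\ge1$. Let $\ell_n\in\cC\cap\Pi_{\theta_n}$ be non-zero vectors with $\ell_{n-1}=B_{w_n}(\theta_{n-1})\ell_n$, and let $\mu\in\bigcap_nC_{w_1\cdots w_n}$. Then $f_\mu$ is minimal, and there is an injective, pinned, equivariant and $O(r)$-flat map $\gamma$ for $f_\mu$ and $T_{\theta,\ell_0}$. Its image contains no line segment or circle arc.
\end{lemma}

\begin{proof}
Minimality follows from the positivity of the matrices. Let $I^{(n)}$ be the interval induced by $w_1\cdots w_n$. We call the images of its four subintervals, before they return, the \textit{floors} of level $n$. Let $\gamma_n$ be the extension to $\overline I$ of the piecewise affine pinned map on $I^{(n)}$. It sends each floor of level $n$ to a segment, its \textit{chord}, and all later $\gamma_m$ agree with $\gamma_n$ at the endpoints of these floors.

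In passing to level $n+1$, each chord is replaced by at least four, and boundedly many, chords of comparable lengths, which make angles $O(r)$ with it. So the lengths of the chords decrease geometrically and $\gamma_n$ converges uniformly to a pinned map $\gamma$. The distance from the arc over a floor to its chord is at most $O(r)$ times the length of that chord. The map $\gamma_n$ is equivariant outside $f_\mu^{-1}(I^{(n)})$, so $\gamma$ is equivariant.

Let $x$ be an endpoint of a subinterval $J$ of $I^{(n)}$, and let $L$ be the line of $T_{\theta_n,\ell_n}$ through $\gamma(x)$. For $m\ge n$ let $J_m\subset J$ be the floor of level $m$ adjacent to $x$. Its chord is the image of a side of the $m$-th polygon under an isometry taking a vertex to $\gamma(x)$. This remains true when the polygons slide, so the isometry takes the line through that vertex to $L$. The chord of $J_m$ is therefore perpendicular to $L$ up to $O(r)$, uniformly in $m$. For $y\in J_m\setminus J_{m+1}$, the distance from $\gamma(y)$ to $\gamma(x)$ is comparable to the length of this chord. So $\gamma(y)-\gamma(x)$ makes an angle $O(r)$ with the chord of $J$. It follows that the arc over every floor lies in a rhombus of angle $O(r)$ about its chord. Inside one floor, the rhombi of the next level meet only at common endpoints. Hence $\gamma$ is injective.

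Suppose $\gamma$ maps some interval to a segment or a circle arc. For large $n$ that interval contains floors over all four subintervals of $I^{(n)}$. As $w_{n+1}$ is proper, one of these subintervals has $0$ in its interior. So $\gamma(I^{(m)})$ is a segment or an arc for large $m$. In the first case all sides of the $m$-th polygon are horizontal, so $\theta_m=0$. In the second all its mirrors pass through the centre of the circle, so sliding is a dilation and $b(\theta_m)$ is proportional to $\ell_m$. Both conclusions contradict $\theta_m\in\Theta$.
\end{proof}

The next lemma allows us to put an arbitrarily long word in front of such a sequence.

\begin{lemma}\label{Lprefix}
Suppose all partial sums of $\theta$ along the itineraries of $w$ have modulus less than $1/100$. If $\gamma$ is injective, pinned, equivariant and $1/100$-flat for $T_{\theta^w,\ell'}$, with $\ell'$ positive, then its extension is injective and $1/10$-flat. Its $j$-th arc lies between $L_{j-1}$ and $L_j$, and $T_j$ preserves the side of the curve on which a point between these lines lies.
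\end{lemma}

\begin{proof}
The extension is a concatenation of copies of the four arcs of $\gamma$, rotated by the partial sums. These copies lie in consecutive rhombi whose sides make angles less than $1/30$ with the horizontal. This gives injectivity and flatness. The lines $L_j$ are within $1/20$ of the vertical, so they meet the curve only at the points $z_j$. Finally, $T_j$ maps the region between $L_{j-1}$ and $L_j$ onto the region between $RL_j$ and $RL_{j-1}$, and it maps the arc of the curve crossing the first region onto the arc crossing the second.
\end{proof}

\section{Existence of words with bounded rotation}

In this section we show that there are many induction sequences along which the rotation vector stays bounded. A word $w$ will correspond to an arc of classes of length about $\|B_w\|^{-2}$, so we look for antichains on which the sum of these numbers is large. Theorem \ref{Tgain} provides them, at the price of a bounded increase of $|\theta|$. Lemma \ref{Lsteer} compensates for this increase, and Theorem \ref{Tbranch} combines the two.

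We begin with the harmonic function $u$ of (T3). Let $\nu$ be its boundary measure, so that for some $\kappa\ge0$
\begin{equation}\label{herglotz}
u(\xi+iy)=\kappa y+\int\frac{y\,d\nu(x)}{(x-\xi)^2+y^2} .
\end{equation}

\begin{lemma}\label{Lharm}
Let $J$ be a compact interval. Let $Y$ range over a compact subset of $\cH$, and consider classes in $H^0(Y)$ with $N(0,0)\asymp1$. There are constants $C_1,t_0$ such that in each case one of the following holds.

(a) The set of $\xi\in J$ such that $N(\xi,t)/\sys(Y_{\xi,t})\to0$ as $t\to\infty$ has positive $\nu$-measure.

(b) For some $\xi\in J$ the surface $Y_{\xi,0}$ has a vertical saddle connection, and $N(\xi,t)\le C_1\sys(Y_{\xi,t})$ for all $t\ge t_0$.
\end{lemma}

\begin{proof}
If $\nu$ vanished on the interior of $J$, then \eqref{herglotz} would give $N(\xi,t)\gtrsim e^t$ on a subinterval, contradicting (T4). By compactness, $\nu(J)\gtrsim1$. For $\delta>0$ let
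$$E=\{\xi\in J: u(\xi+iy)\ge\delta\text{ for all }0<y\le1\}.$$
Every point of $J\setminus E$ is the centre of an interval of some radius $y\le1$ and $\nu$-measure at most $2\delta y$. A covering argument gives $\nu(J\setminus E)\lesssim\delta$. We fix $\delta$ so that $\nu(E)\gtrsim1$.

For a saddle connection $\sigma$ on $Y$ let $v_\sigma$ be its vertical length, and let $\xi_\sigma$ be the parameter at which it is vertical. With $y=e^{-2t}$, its length on $Y_{\xi,t}$ is
\begin{equation}\label{length}
|\sigma|_{\xi,t}=v_\sigma\,y^{-1/2}\max(|\xi-\xi_\sigma|,y).
\end{equation}
Let $\mathcal S$ be the set of those $\sigma$ which are shortest on $Y_{\xi,t}$ for some $\xi\in E$ and $t\ge t_0$. A shortest saddle connection has length at most $2$. So, if $t_0$ is large, such $\sigma$ and $\xi$ satisfy $v_\sigma\gtrsim1$ and $|\xi-\xi_\sigma|\le4v_\sigma^{-2}$. We claim that
\begin{equation}\label{sum}
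\sum_{\sigma\in\mathcal S}v_\sigma^{-2}\lesssim1 .
\end{equation}

Let $W_T$ be the $Ce^{-2T}$-neighbourhood of $E$, with $C$ large. Given $\sigma\in\mathcal S$, let $T\ge0$ be the least integer with $e^T\ge v_\sigma$. The interval $|\xi-\xi_\sigma|\le e^{-2T}$ lies in $W_T$, and $|\sigma|_{\xi,T}\le1$ on it. So the sum in \eqref{sum} is
$$\lesssim\sum_{T\ge0}\int_{W_T}n(Y_{\xi,T})\,d\xi .$$
Take $\cB'$ as in (T2), containing $Y_{\xi,0}$ for all $\xi\in W_0$. For each integer $t\ge0$ let $P_t$ be a maximal $e^{-2t}$-separated subset of $\{\xi\in W_t:Y_{\xi,t}\in\cB'\}$. Split each integral according to the last integer $t\le T$ with $Y_{\xi,t}\in\cB'$. By (T2) the total is $\lesssim\sum_te^{-2t}\,\#P_t$.

The hyperbolic unit discs $D$ about the points $\xi+ie^{-2t}$, with $\xi\in P_t$, have bounded overlap. On them $u\gtrsim1$, by Harnack's inequality, and the Green function with pole at $i$ is $\gtrsim e^{-2t}$. Since $u$ is never constant, compactness of $\cB'$ gives $\int_D|\nabla u|^2u^{-2}\gtrsim1$. The function $\sqrt u$ is positive and superharmonic, with $-\Delta\sqrt u=|\nabla u|^2/(4u^{3/2})$. The Green potential of this density at $i$ is at most $\sqrt{u(i)}$. Hence $\sum_te^{-2t}\,\#P_t\lesssim1$, which proves \eqref{sum}.

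For $L>0$ let $D_\sigma(L)$ be the set of $\xi$ such that the closed interval with centre $\xi_\sigma$ and radius $|\xi-\xi_\sigma|$ has $\nu$-measure at most $Lv_\sigma^{-2}$. Then $\nu(D_\sigma(L))\le Lv_\sigma^{-2}$. For $\xi\notin D_\sigma(L)$, \eqref{herglotz} and \eqref{length} give
\begin{equation}\label{Nsigma}
N(\xi,t)\le\sqrt{5/L}\;|\sigma|_{\xi,t}\qquad\text{for all }t .
\end{equation}
By \eqref{sum}, for every $L$, $\nu$-almost every $\xi$ lies in only finitely many of the sets $D_\sigma(L)$, $\sigma\in\mathcal S$. If $Y_{\xi,0}$ has no vertical saddle connection, then the shortest one on $Y_{\xi,t}$ leaves every finite set as $t\to\infty$. So (a) holds if such $\xi$ have positive measure in $E$. Otherwise we use \eqref{sum} to fix a uniform $L$, so small that $\sum_{\sigma\in\mathcal S}\nu(D_\sigma(L))<\nu(E)$. Then \eqref{Nsigma} gives (b).
\end{proof}

\begin{theorem}\label{Tgain}
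There is a compact set $K_0\subset\Theta$ of unit vectors with the following property. For every compact set $K\subset\Theta$ of unit vectors there is $C_2$ such that, for all $\theta\in K$ and all $M>0$, there is a finite antichain $\Gamma$ with $\sum_{w\in\Gamma}\|B_w\|^{-2}>M$ and
$$\theta^w/|\theta^w|\in K_0,\qquad M\|B_w\|^{-1}<|\theta^w|<C_2\qquad\text{for all }w\in\Gamma .$$
\end{theorem}

\begin{proof}
Choose $\lambda\in\R_+^4$ and $\tau\in\cT$ orthogonal to $\theta$, with $\omega(\tau,\lambda)=1$. Choose $c_0>0$ such that
$$\lambda(c,\xi)=\lambda+c\tth+\xi\tau$$
is positive for $|c|,|\xi|\le3c_0$. These choices can be made in compact sets depending only on $K$. For $|c|\le c_0$ the surface $Y^c=S(\lambda+c\tth,\tau)$ has area one and $\tth\in H^0(Y^c)$. Let $N(c,\xi,t)$ be the Hodge norm of $\tth$ on $Y^c_{\xi,t}$. A set $G\subset[-c_0,c_0]\times[-2c_0,2c_0]$ will be called \textit{$(T,C_3)$-thick} if $Y^c_{\xi,T}\in\cB$ and $N(c,\xi,T)\le C_3$ on $G$.

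\medskip
\textit{Step 1.} We claim that, for large $T$, a $(T,C_3)$-thick set $G$ yields a finite antichain with
\begin{equation}\label{step1}
\sum\|B_w\|^{-2}\gtrsim\int_Ge^TN(c,\xi,T)^{-1.1}\,dc\,d\xi,\qquad e^T\|B_w\|^{-1}\lesssim|\theta^w|\lesssim1,
\end{equation}
and $\theta^w/|\theta^w|\in K_0$. The constants depend only on $K$ and $C_3$. Furthermore each polygon $P_w=\{(c,\xi):\lambda(c,\xi)\in C_w\}$ is non-empty, and its $\xi$-projection lies within $O(e^{-2T})$ of that of $G$.

Let $G_j$ be the part of $G$ where $C_3e^{-j-1}<N\le C_3e^{-j}$. For some $j\ge0$ we have $e^{1.2j}|G_j|\gtrsim\int_GN^{-1.1}$. Put $t=t_1+j/0.45$, with $t_1$ a large constant, and $T'=T+t$. Apply (T1), (T3) and (T4), with Markov's inequality, to the surface $Y^c_{\xi,T}$ for $(c,\xi)\in G_j$. For at least a tenth of the $\xi'\in[\xi,\xi+e^{-2T}]$ we get $Y^c_{\xi',T'}\in\cB$ and
\begin{equation}\label{Nrange}
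e^{-j}\lesssim N(c,\xi',T')\le e^{0.45t}C_3e^{-j}\lesssim1 .
\end{equation}

By Lemma \ref{Lsection} and compactness there is a compact set $\mathcal K\subset\R_+^4\times\cT$ such that, for every $Y\in\cB$, the surface $Y_{\xi,0}$ has a section with data in $\mathcal K$ for a definite proportion of $\xi\in[0,1]$. So we obtain a set $G'$, of measure $\gtrsim|G_j|$, on which \eqref{Nrange} holds up to constants, and on which $Y^c_{\xi,T'}$ has such a section and no vertical saddle connection. As $T$ is large, the section lies in the image of $I$. By Lemma \ref{Lsection}, each point of $G'$ lies in a polygon $P_w$ with
$$\bigl(e^{T'}B_w^{-1}\lambda(c,\xi),\ e^{-T'}B_w^{-1}\tau\bigr)\in\mathcal K .$$
Let $K_0$ be the set of unit vectors orthogonal to both members of some pair in $\mathcal K$. Then $\theta^w/|\theta^w|\in K_0$, $\|B_w\|\asymp e^{T'}$ and $|\theta^w|\asymp N(c,\xi,T')$. In particular $\|B_w\||\theta^w|\gtrsim e^{T+1.2j}$.

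On the whole of $P_w$ the vector $B_w^{-1}\lambda(c,\xi)$ is positive, and its scalar product with $\Omega B_w^{-1}\tau$ is $1$. So its norm is $O(e^{-T'})$. Two points of $P_w$ therefore satisfy
$$\xi-\xi'=\omega(\lambda(c,\xi),\lambda(c',\xi'))=O(e^{-2T'}),\qquad(c-c')B_w^{-1}\tth=O(e^{-T'}).$$
Thus $P_w$ has area $\lesssim\|B_w\|^{-2}e^{-T-1.2j}$. These polygons cover $G'$, which gives \eqref{step1}. A move applied after one of our words shortens the induced interval by $\gtrsim e^{-T'}$, so nested families of our words have bounded size. They split into boundedly many antichains, and one of these proves the claim.

\medskip
\textit{Step 2.} Given $(c,\xi)$ and a large $T$, there is $t\ge T/2-O(1)$ with $\sys(Y^c_{\xi,t})=e^{t-T}$. Put $y=e^{-2t}$ and $r=N(c,\xi,t)/\sys(Y^c_{\xi,t})$. By (T1) and (T3) there is a subset of $[\xi+y/2,\xi+y]$, of measure at least $y/4$, on which $Y^c_{\cdot,T}\in\cB$ and $N(c,\cdot,T)\lesssim r$. The integral of $e^TN(c,\cdot,T)^{-1.1}$ over this subset is
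\begin{equation}\label{step2}
\gtrsim e^Ty\,r^{-1.1}=r^{-0.1}\,e^{-t}/N(c,\xi,t)=r^{-0.1}\sqrt{y\,u(\xi+iy)} .
\end{equation}

\medskip
\textit{Step 3.} Apply Lemma \ref{Lharm} to each $Y^c$, with $J=[-c_0,c_0]$. Let $V_c(T)$ be the integral of $e^TN^{-1.1}$ over those $|\xi|\le2c_0$ for which $Y^c_{\xi,T}\in\cB$ and $N(c,\xi,T)\le1$.

Suppose (a) holds for $c$, on a set of $\nu$-measure $m>0$, and let $r_0>0$ be small. For all large $T$ we have $r\le r_0$ on a set of $\nu$-measure $m/2$. From the corresponding intervals $[\xi-y,\xi+y]$ choose disjoint ones $J_i$ with $\sum\nu(J_i)\ge m/6$. By \eqref{herglotz} and \eqref{step2},
$$V_c(T)\gtrsim r_0^{-0.1}\sum_i\sqrt{\nu(J_i)}\gtrsim r_0^{-0.1}\sqrt m .$$
So $V_c(T)\to\infty$. If this happens for a set of $c$ of positive measure, then $\int V_c(T)\,dc\to\infty$ by Fatou's lemma, and Step 1 with $C_3=1$ proves the theorem.

Otherwise (b) holds for almost every $c$, with some $\xi$ and some vertical saddle connection $\sigma$. A fixed neighbourhood of $\sigma$ embeds conformally in all the surfaces $Y^c_{\xi,t}$, $t\ge0$. The period of $\tth$ on $\sigma$ is thus bounded by a fixed multiple of $N(c,\xi,t)$, which tends to zero. So this period vanishes, and $\xi$ is determined by the homology class of $\sigma$, independently of $c$. There are countably many such classes. Hence there are a single $\xi$ and a set of $c$ of positive measure for which $r\le C_1$ and $\sys(Y^c_{\xi,t})\asymp e^{-t}$ for all $t\geq t_0$, the latter with constants depending on $\theta$.

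For every large $T$, Step 2 now gives a $(T,C_3)$-thick set, where $C_3\asymp C_1$ depends only on $K$. By \eqref{step2} the integral in \eqref{step1} is bounded below independently of $T$. The polygons given by Step 1 lie at distance $\asymp e^{-T}$ from $\xi$ in the second coordinate. For widely spaced values of $T$ they are disjoint, so the corresponding antichains together form an antichain. Taking enough values of $T$ finishes the proof.
\end{proof}

Fix an open cone $\cU$, invariant under reversal, such that $\overline{\cU}\subset\Theta$, where closures are taken in $\R^4\setminus\{0\}$. We choose it to contain $K_0$ and all the vectors $\pm(y,1,-1,0)$ with $|y|\le1$. Integer vectors cannot be contracted indefinitely, and the next lemma says that this is the only obstruction.

\begin{lemma}\label{Lsteer}
Let $K\subset\Theta$ be a compact set of unit vectors and let $\eta>0$. With finitely many exceptions, all proportional to integer vectors, every $\theta\in K$ has a descendant in $\cU$ of norm less than $\eta$.
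\end{lemma}

\begin{proof}
The gcd of a set of real numbers is the largest $g$ such that they all lie in $g\Z$, or $0$ if there is no such $g$. If the lemma fails, there is a convergent, possibly constant, sequence of exceptions $\theta_n\in K$ with $\gcd(\theta_n)\to0$. Let $Z$ consist of all limit points of sequences $\theta_n^{w_n}$, and of their reversals. It is closed and invariant under moves and reversal. It is enough to show that $Z$ contains arbitrarily small vectors of $\cU$. We write $U(a,b,c,d)=(b,c,a+2d,d)$ for the move \eqref{move} with $k=0$.

Along a subsequence there are two positions at which the entries of $\theta_n$ have opposite signs and gcd tending to zero. Otherwise, comparing each entry with the largest or the smallest one, we would find that $\gcd(\theta_n)$ is bounded below. Using $U$ and reversal we can bring any two entries, unchanged, to the outer positions. So we have vectors $(a,b,c,d)$ with $a>0>d$ and $\gcd(a,d)\to0$. Let $p$ and $q$ be the limits of $b-a-d$ and $c-a-d$. They are not both zero. Indeed the limit vector is non-zero and orthogonal to some $\tau\in\cT$, whereas
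$$(a,a+d,a+d,d)\cdot\tau=a(\Omega\tau)_4-d(\Omega\tau)_1 .$$

If $a>|d|$, the move $A_k$ followed by $U^2$ preserves $b-a-d$ and $c-a-d$. The new outer entries are $a'=d+(k+1)(a+d)$ and $d'=d+k(a+d)$, and we choose $k$ so that $a'\ge0\ge d'$. If $a<|d|$ we use the mirror image. Each step lowers $|a|+|d|$ by twice the smaller term, and leaves that term unchanged while it is less than half of the other. This Euclidean algorithm leads to outer entries which tend to zero with $n$. We can stop with $d\ne0$, and we can stop with $a\ne0$, because a vanishing entry arises only when there are two choices of $k$. Now $U^3$ adds $2d$ to the first three entries. Therefore $Z$ contains
\begin{equation}\label{rule}
\begin{aligned}
&(x,p+x,q+x,0)&&\text{for all $x$ with the sign of $d$},\\
&(x,q+x,p+x,0)&&\text{for all $x$ with the sign of $a$}.
\end{aligned}
\end{equation}
The same argument gives \eqref{rule} for any $(a,b,c,d)\in Z$ such that $a/d$ is negative and irrational.

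We identify $(y,z,t,0)$ with the triple $(y,z,t)$, and call a triple \textit{free} if $Z$ contains all its translates $(y+x,z+x,t+x)$. The move $U$ permutes triples cyclically. So by \eqref{rule} there is a triple with $y\ne z$ such that $Z$ contains all its translates whose first two entries have opposite signs. Let $(y,z,t)$ be such a translate, with $y/z$ irrational. Reversing $(y,z,t,0)$ and applying $U^2$ gives $(z,2y,t+2y,y)$. Reversing $(z,t,y,0)$ and applying $U$ gives $(y,t,2z,z)$. By the second line of \eqref{rule}, $Z$ contains the translates of $(y,z,t+y)$ whose second entry has the sign of $z-y$, and the translates of $(y,z,t-z)$ whose first entry has the sign of $y-z$. As the initial translate varies, both $y$ and $-z$ fill densely the interval between $0$ and $y-z$. Hence
\begin{equation}\label{free}
(y,\ z,\ t+\kappa(y-z))\quad\text{is free for all }0\le\kappa\le1 .
\end{equation}

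In particular non-constant free triples exist, and \eqref{free} applies to every one of them. If two entries coincide, we permute cyclically so that $z=t$, and separate them by \eqref{free} without changing the diameter. If the entries are distinct, we permute so that they are monotone, and then \eqref{free} decreases the diameter. Free triples form a closed set, so there are non-constant ones of arbitrarily small diameter. After a cyclic permutation and a translation, such a triple is a small multiple of $\pm(y,1,-1)$ with $|y|\le1$.
\end{proof}

Since regular vectors are dense in $\theta^\perp\cap\R_+^4$, we can fix a finite set $\mathcal P$ of proper words such that, for every $\theta\in\overline{\cU}$, the plane $\theta^\perp$ meets $C_p$ for some $p\in\mathcal P$. Then $\theta^p\in\Theta$.

\begin{theorem}\label{Tbranch}
For every $M$ there are a finite set $\cG$ of words with prefixes in $\mathcal P$, constants $\delta,C_*>0$, and antichains $\Gamma(\hat\theta)\subset\cG$, depending measurably on the direction of $\hat\theta\in\cU$, with the following properties.

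(i) $\sum_{w\in\Gamma(\hat\theta)}\|B_w\|^{-2}\ge M$.

(ii) If $w\in\Gamma(\hat\theta)$ and $|\theta-\hat\theta|\le\delta|\hat\theta|$, then $\theta^w\in\cU$ and $\|B_w\||\theta^w|\ge M|\theta|$.

(iii) If $\theta_{n+1}=\theta_n^{w_{n+1}}$, where $w_{n+1}\in\Gamma(\hat\theta_n)$, $|\theta_n-\hat\theta_n|\le\delta_n|\hat\theta_n|$ and $\sum\delta_n\le\delta$, then $|\theta_n|\le C_*|\theta_0|$ for all $n$.
\end{theorem}

\begin{proof}
Each of our antichains consists of one word, with a prefix in $\mathcal P$, followed by an antichain from Theorem \ref{Tgain}. We take the number $M$ in that theorem large enough to absorb the effect of the first word. Then (i) holds, and (ii) holds near the vector for which the antichain was built. It remains to arrange (iii).

Let $C_2\geq1$ be the constant of Theorem \ref{Tgain} for the unit vectors of $\overline{\cU}$. By that theorem and repeated use of Lemma \ref{Lsteer} with $\eta=1/2$, there is $H$ such that every primitive integer vector of $\Theta$ has a descendant in $\cU$ of norm at most $H$. Put $L=C_2H$. By Lemma \ref{Lsteer} there is a finite set $E$ of primitive integer vectors of $\overline{\cU}$, containing all those of norm at most $L$, such that every $\theta\in\overline{\cU}$ outside their rays has an antichain as above with
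\begin{equation}\label{typeI}
|\theta^w|<\Psi_0(\theta):=|\theta|/(8L).
\end{equation}

Near the ray of $m\in E$ we write $\theta=gm+e$ with $e\perp m$, and put $\Psi_m(\theta)=g-\kappa|e|$. As the vectors of $E$ are mixed, we can choose $\kappa$ so that any vector $e'$ with entries of one sign is at distance at least $2|e'|/\kappa$ from each line $\R m$. Take three linearly independent regular vectors in $m^\perp\cap C_p$, with $p\in\mathcal P$, and a long word of each. For every non-zero $e\perp m$, one of these three words makes the entries of $e^w$ of one sign, with $|e^w|\ge\kappa|e|$. This remains true when the word is extended. Extend each word until $m$ has a descendant in $\cU$ of norm at most $H$, and append an antichain from Theorem \ref{Tgain}. For $w$ in the antichain selected by $e$, the vector $m'=m^w$ lies in $E$, satisfies $|m'|\le L$, and
\begin{equation}\label{typeII}
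\Psi_{m'}(\theta^w)\le g+|e^w|-2|e^w|\le\Psi_m(\theta).
\end{equation}

We use these antichains on thin conical neighbourhoods $N_m$ of the rays. They are chosen so thin that the closure of $B_w^TN_m$ misses $\overline{N_{m''}}$ for $m''\ne m'$, and that $|\theta|/(4|m|)<\Psi_m(\theta)\le|\theta|$ holds on $\overline{N_m}$, and likewise for $m'$ on the closure of $B_w^TN_m$. In particular $\Psi_0<\Psi_{m'}$ on the latter set. Outside the sets $N_m$, compactness lets us use finitely many antichains satisfying \eqref{typeI}. This defines $\Gamma$ and $\cG$, and gives (ii) for small $\delta$.

In (iii), put $\psi_n=\Psi_m(\theta_n)$ if $\hat\theta_n\in N_m$, and $\psi_n=\Psi_0(\theta_n)$ otherwise. Then $\psi_n\asymp|\theta_n|$. The functions $\Psi$ are Lipschitz, so \eqref{typeI} and \eqref{typeII} give $\psi_{n+1}\le(1+O(\delta_n))\psi_n$.
\end{proof}

\section{Existence of invariant curves}

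In this section we prove that the sequences given by Theorem \ref{Tbranch} produce a set of classes of positive measure. We first estimate how a class depends on the words and on the rotation vector, and prove a transversality lemma. We then choose the words at random and prove Theorem \ref{Tpos}, from which Theorems \ref{TA} and \ref{TB} are deduced.

Identify $V_\theta$ with the orthogonal complement of $b(\theta)$ in $\Pi_\theta$. As $\varepsilon\to0$, the plane $V_{\varepsilon\theta}$ tends smoothly to $\{\theta,\tth\}^\perp$. We thus have a plane bundle over $[0,r]\times S^3$, which is necessarily trivial. A smooth orthonormal frame gives an angular coordinate $\zeta\in\R/\pi\Z$ for classes. Below, the actual rotation vector is $\varepsilon\theta$ with $|\theta|\lesssim1$. We allow $\varepsilon=0$, and then $\Pi_{\varepsilon\theta}$ means $\theta^\perp$.

Fix a closed convex cone $\cC\subset\R_+^4\cup\{0\}$ whose interior contains $\overline{C_p}$ for all $p\in\mathcal P$. Let $\mathcal A^\varepsilon(\theta)$ be the arc of classes of $\cC\cap\Pi_{\varepsilon\theta}$, and let $F_w(\theta,\cdot)$ be the map on classes induced by $B_w(\varepsilon\theta)$. For $\theta$ near $\overline{\cU}$ the vector $\tth$ is uniformly mixed, so the norm of a positive vector is comparable to that of its image in $V_{\varepsilon\theta}$. For $\varepsilon=0$ the matrix $B_w$ preserves the area form induced by $\omega$. Hence there is $C_0$, depending only on $\cU$ and $\cC$, with the following property. If $w$ and $\theta$ are as in Theorem \ref{Tbranch}(ii), and $\varepsilon$ is small in terms of $\cG$, then $F_w$ maps $\mathcal A^\varepsilon(\theta^w)$ into $\mathcal A^\varepsilon(\theta)$, and
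\begin{equation}\label{deriv}
C_0^{-1}\|B_w\|^{-2}\le|\partial_\zeta F_w|\le C_0\|B_w\|^{-2}\qquad\text{on }\mathcal A^\varepsilon(\theta^w).
\end{equation}
We now fix $M=4C_0$ and the objects given by Theorem \ref{Tbranch}. We also fix a smooth choice of a unit vector $\ell^*(\theta)\in\cC\cap\Pi_{\varepsilon\theta}$, as a function of $\varepsilon|\theta|$ and $\theta/|\theta|$.

Let $\theta(s)=\theta+sh$, where $h\ne0$ has non-negative entries. A \textit{chain} of depth $n$ is a sequence $\mathbf w=(w_1,\dots,w_n)$ in $\cG$. We consider it only on intervals of $s$ on which the conclusions of Theorem \ref{Tbranch}(ii) and (iii) hold at each step. Let $\theta_i(s)$ and $h_i$ be the descendants of $\theta(s)$ and $h$ under $w_1\cdots w_i$, and put
$$\zeta_n=[\ell^*(\theta_n)],\qquad\zeta_{i-1}=F_{w_i}(\theta_{i-1},\zeta_i),\qquad\zeta_{\mathbf w}(s)=\zeta_0,$$
$$a_i=\prod_{l\le i}|\partial_\zeta F_{w_l}(\theta_{l-1},\zeta_l)|,\qquad e_i=|\theta_i|/|h_i| .$$
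Thus $a_i$ and $e_i$ are the scales in $\zeta$ and in $s$ at depth $i$. There is $q\in(1/2,1)$ such that
\begin{equation}\label{scales}
a_{i+1}\le\frac{a_i}4,\qquad\frac{a_{i+1}}{e_{i+1}}\le\frac{a_i}{4e_i},\qquad e_{i+1}\gtrsim e_i,\qquad e_n\lesssim q^{n-i}e_i .
\end{equation}
The first two inequalities follow from \eqref{deriv} and Theorem \ref{Tbranch}(ii), and the third holds because $\cG$ is finite. For the last, consider the four ratios of the entries of $\theta_i$ to those of $h_i$, for $i\ge1$. They have both signs, and the ratios at depth $i+1$ are averages of them with weights bounded below. So their oscillation decays geometrically.

The derivative $\zeta_{\mathbf w}'$ is a sum of $n+1$ terms, the $i$-th being $O(a_i/e_i)=O(4^{-i}/e_0)$. Suppose we extend $\mathbf w$ to a chain $\mathbf w^+$ and replace $s$ by $s^+=s+O(e_n)$. By \eqref{scales} this changes $\zeta_i$, $\log a_i$, $\log|\theta_i|$ and the direction of $\theta_i$ by $O(q^{n-i})$. Summing over $i$, we get
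\begin{equation}\label{C1}
|\zeta'_{\mathbf w}|\lesssim1/e_0,\qquad|\zeta_{\mathbf w^+}(s)-\zeta_{\mathbf w}(s)|\lesssim a_n,\qquad|\zeta'_{\mathbf w^+}(s^+)-\zeta'_{\mathbf w}(s)|\lesssim q^n/e_0 .
\end{equation}

Two chains $\mathbf w,\bar{\mathbf w}$ \textit{split at depth $j$} if their first $j$ words agree and their next words have disjoint cones. We then freeze the values of $a_j$ and $e_j$, work on an interval of length $O(e_j)$, and put
$$D(s)=(\zeta_{\mathbf w}(s)-\zeta_{\bar{\mathbf w}}(s))/a_j .$$
We have $D=(\zeta_j-\bar\zeta_j)Q$, where $a_jQ$ is the mean of the derivative of $F_{w_1}\circ\dots\circ F_{w_j}$ between $\zeta_j$ and $\bar\zeta_j$. By \eqref{scales}, $|Q|\asymp1$, and $Q$ has bounded first and second derivatives in the variables $(s/e_j,\zeta_j,\bar\zeta_j)$. So the estimates \eqref{C1}, applied from depth $j$ onwards, carry over to $D$.

\begin{lemma}\label{Ltrans}
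There are $n_0$ and $\beta_0>0$ such that, for small $\varepsilon$, any two chains which split at depth $j$ and have depth at least $j+n_0$ satisfy $|D|+e_j|D'|\ge\beta_0$.
\end{lemma}

\begin{proof}
By the preceding remarks we may assume $j=0$ and $|\theta|=|h|=1$. Suppose that $D$ and $D'$ tend to zero along a sequence of examples in which $\varepsilon\to0$ and the depths tend to infinity. By \eqref{C1} we can truncate the chains at a large fixed depth and then let $\varepsilon\to0$. So we may assume $\varepsilon=0$.

Then $\zeta_{\mathbf w}$ is the class of $\lambda(s)=B_{w_1\cdots w_n}\ell^*(\theta_n(s))$, which we divide by a constant to make it a unit vector at the given parameter. Differentiating $\theta\cdot\lambda=0$, and using the invariance of $\omega$, we get
$$\omega(\tth,\lambda')=-h\cdot\lambda,\qquad\omega(\lambda,\lambda')=O(a_n/e_n)\to0 .$$
The plane spanned by $\lambda$ and $\tth$ is Lagrangian, so these two numbers determine $\lambda'$ modulo this plane. That is all which matters for $\zeta'_{\mathbf w}$. We can therefore choose bounded representatives and pass to the limit, for both chains. We obtain vectors $\lambda,\lambda',\bar\lambda,\bar\lambda'$ with $\omega(\lambda,\lambda')=\omega(\bar\lambda,\bar\lambda')=0$.

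The vectors $\lambda$ and $\bar\lambda$ have the same class, and lie in the cones $B_{w_1}\cC$ and $B_{\bar w_1}\cC$, which meet only at $0$. So $\bar\lambda=p\lambda+c\tth$ with $c\neq0$, and $p>0$ since $\tth$ is mixed. The function $\omega(\lambda,\bar\lambda)$ is a smooth multiple of $\sin D$, so its derivative vanishes in the limit. But this derivative is
$$\omega(\lambda',\bar\lambda)+\omega(\lambda,\bar\lambda')=c\,\bigl(h\cdot\lambda+h\cdot\bar\lambda/p\bigr)\ne0. \qedhere$$
\end{proof}

We say a class is \textit{good} for a small vector $\theta$ if it equals $[\ell_0]$ for sequences as in Lemma \ref{Lcurve}, with our $\cG$ and $\cC$, such that $\theta_n\in\overline{\cU}$ and $|\theta_n|\le C_*|\theta|$ for $n\geq1$. This is a closed condition.

\begin{theorem}\label{Tpos}
There are $\varepsilon_0,s_*,m_*>0$ such that the following holds for all unit vectors $\theta\in\cU$ and $h\ge0$.

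(i) If $0<\varepsilon<\varepsilon_0$, then for almost every $|s|<s_*$ the classes which are good for $\varepsilon\theta(s)$ have positive measure.

(ii) There is a set $Z$, of measure at least $m_*$, of pairs $(s,\zeta)$ with $|s|<s_*$ and $\zeta\in\mathcal A^0(\theta(s))$, such that the measure of $\{(s,\zeta)\in Z:\zeta\text{ is not good for }\varepsilon\theta(s)\}$ tends to zero with $\varepsilon$.
\end{theorem}

\begin{proof}
\textit{Step 1.} We reveal the parameter $s$ gradually, and choose each word as soon as $s$ is known precisely enough. Put $\delta_n=\delta'/(n+1)^2$ with $\delta'$ small. Let $k_0$ be the least integer with $s_*:=2^{-k_0}\le\delta_0$. Let $U=(U_k)_{k>k_0}$ be independent and uniform on $[-1,1]$, and put
$$s_k=\sum_{k_0<i\le k}2^{-i}U_i,\qquad s=\lim s_k .$$
The variable $2^k(s-s_k)$ has a Lipschitz density $\phi$, independent of $k$, which is supported on $[-1,1]$ and positive on $(-1,1)$.

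For $n\geq1$, once $w_1,\dots,w_n$ have been chosen, let $k_n$ be the least $k\ge k_{n-1}$ with $2^{-k}\le\delta_ne_n(s_k)$. For $n\geq0$, choose $w_{n+1}\in\Gamma(\theta_n(s_{k_n}))$ at random, with probability proportional to $\|B_w\|^{-2}$. By \eqref{scales} we have $2^{-k_n}\asymp\delta_ne_n$. None of this depends on $\varepsilon$.

By Theorem \ref{Tbranch}, the words $w_1,\dots,w_{n+1}$ form a chain on the interval of radius $2^{-k_n}$ about $s_{k_n}$, which contains $s$ and all later $s_k$. So the limit $\zeta^\varepsilon=\lim_n\zeta_{(w_1,\dots,w_n)}(s)$ exists. It is continuous in $\varepsilon$, and for $\varepsilon>0$ it is good for $\varepsilon\theta(s)$. We shall show that its conditional law given $U$ has a density in $L^2$.

\medskip
\textit{Step 2.} Take a second sequence of words, conditionally independent of the first given $U$, with limit $\bar\zeta^\varepsilon$. Condition on everything up to the moment when the two sequences split, at depth $j$ say. For $k\ge k_j$ consider the two chains formed by the words chosen while only $U_i$, $i\le k$, are known. The depth $n$ of either one satisfies $2^{-k}\asymp\delta_ne_n$ and $n-j\gtrsim k-k_j$. For these two chains put
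$$d_k=D(s_k),\qquad v_k=e_jD'(s_k),\qquad\eta_k=2^{-k}/e_j .$$
By \eqref{scales} we have $a_n/a_j\lesssim4^{j-n}e_n/e_j\lesssim4^{j-n}n^2\eta_k$. Hence \eqref{C1} gives $|v_k|\lesssim1$ and
\begin{equation}\label{increments}
|d_{k+1}-d_k-\eta_{k+1}v_kU_{k+1}|\le r_k\eta_k,\qquad|v_{k+1}-v_k|\le r_k,
\end{equation}
where $r_k=C(j+1)^2q_1^{k-k_j}$ for some constants $C$ and $q_1<1$.

Let $k^*=k_j+\lceil C'\log(j+2)\rceil$. We take $C'$ so large that Lemma \ref{Ltrans} applies at time $k^*$, and that $\sum_{k\ge k^*}(r_k+\eta_k)$ is much smaller than $\beta_0$. Condition further on everything up to time $k^*$. If $|v_{k^*}|<\beta_0/2$, then $d_\infty=(\zeta^\varepsilon-\bar\zeta^\varepsilon)/a_j$ satisfies $|d_\infty|\ge\beta_0/4$.

If $|v_{k^*}|>\beta_0/4$, then $|v_k|\asymp1$ for all $k\ge k^*$. In this case let
$$p_k(y)=\EE\left[\frac1{\eta_k|v_k|}\,\phi\left(\frac{y-d_k}{\eta_kv_k}\right)\right]$$
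be the density of $d_k+v_k(s-s_k)/e_j$. The same density is given by the formula for $p_{k+1}$, with $d_k+\eta_{k+1}v_kU_{k+1}$ and $v_k$ in place of $d_{k+1}$ and $v_{k+1}$. Since $\phi$ is Lipschitz, \eqref{increments} gives
$$|p_{k+1}(y)-p_k(y)|\lesssim\frac{r_k}{\eta_k}\,\PP\bigl(|d_k-y|\le C\eta_k\bigr)\lesssim r_k\sup p_k .$$
So $p_k$ converges uniformly, and $d_\infty$ has a continuous density which is $\lesssim\sup p_{k^*}\lesssim1/\eta_{k^*}\lesssim(j+2)^{C''}$.

In both cases the conditional probability that $|\zeta^\varepsilon-\bar\zeta^\varepsilon|\le r$, divided by $2r$, is $\lesssim(j+2)^{C''}/a_j$ for all $r>0$, and it has a limit as $r\to0$. This limit is continuous in $\varepsilon$, because both cases are open conditions and $p_k$ converges uniformly in $\varepsilon$.

\medskip
\textit{Step 3.} By \eqref{deriv} and Theorem \ref{Tbranch}(i), each word is chosen with probability at most $|\partial_\zeta F_w|/4$. So, given $U$ and the first sequence, the second agrees with it up to depth $j$ with probability $\lesssim4^{-j}a_j$. The series $\sum_j4^{-j}(j+2)^{C''}$ converges. By dominated convergence,
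$$\mathcal E(\varepsilon)=\lim_{r\to0}\frac1{2r}\,\PP\bigl(|\zeta^\varepsilon-\bar\zeta^\varepsilon|\le r\bigr)$$
exists, is uniformly bounded, and is continuous in $\varepsilon$. As in \cite{PS}, it follows that the conditional law of $\zeta^\varepsilon$ given $U$ almost surely has a density $g^\varepsilon_U$, and that $\EE\int(g_U^\varepsilon)^2=\mathcal E(\varepsilon)$. The law of $s$ is equivalent to Lebesgue measure on $(-s_*,s_*)$, so this proves (i).

As $\varepsilon\to0$, the functions $g^\varepsilon$ converge weakly to $g^0$ in $L^2(\PP\times d\zeta)$, and their norms converge. So they converge strongly, and the measure of $\{g^0>0,\ g^\varepsilon=0\}$ tends to zero. By the Cauchy--Schwarz inequality, $\{g^0>0\}$ has measure at least $1/\mathcal E(0)$. Push the measure $\PP\times d\zeta$ on this set forward to the $(s,\zeta)$-plane. The result has a bounded density, and the set $Z$ where this density is positive satisfies (ii).
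\end{proof}

We can now prove our main results.

\begin{proof}[Proof of Theorem \ref{TA}]
Let $\Delta_\varepsilon$ be a measurable set, of maximal measure, on which the conclusion holds. Let $\chi$ be a weak-$*$ limit of the indicator functions of $\Delta\setminus\Delta_\varepsilon$ along a sequence $\varepsilon\to0$. We have to show that $\chi=0$ almost everywhere.

Call a word $w$ \textit{balanced} if the ratios of the entries of $B_w^T\one$ are bounded by a large fixed constant. Almost every $\lambda$ has arbitrarily long balanced words. Indeed, the Teichm\"uller flow preserves a finite measure in the Lebesgue class \cite{Ma,Ve}. By Poincar\'e recurrence and Lemma \ref{Lsection}, for almost every $(\lambda,\tau)$ there are arbitrarily long words of $\lambda$ for which $B_w^T\Omega\tau$ is nearly proportional to $\Omega\tau$, and we may take $\tau$ in a fixed compact set. Also, almost every $\lambda$ is regular, so its cones shrink to its ray. By the martingale convergence theorem it is enough to show that $\chi$ vanishes on a definite proportion of $C_w\cap\Delta$, for every balanced $w$ such that this set has diameter less than $\delta$.

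Consider a line $v'+\R h$ with $h$ positive and $v'\notin\R h$. We claim that some vector on it has a descendant in $\Theta$, and so, by Theorem \ref{Tgain}, one in $\cU$. Suppose the line contains a vector $\theta$ for which $\theta_1+\theta_4$ and one of $\theta_2,\theta_3$ have opposite signs. Then \eqref{move} is mixed and not monotone for large $k$. If there is no such vector, these three increasing functions vanish at the same point, so the line contains a multiple of $(1,0,0,-1)$. Its image under $A_0^T$ then contains a multiple of $(0,0,1,1)$, and hence no multiple of $(1,0,0,-1)$. So the first case applies to the image.

For balanced $w$, the lines $B_w^T(v+\R\one)$ form a precompact family up to scaling. So there is a word $w'$, from a fixed finite list, such that $B_{ww'}^T(v+\R\one)$ meets $\cU$. After scaling and an affine change of parameter, this line has the form $\theta(s)$ of Theorem \ref{Tpos}. Let $Z$ be the set given by that theorem. For $\lambda\in C_{ww'}\cap\Delta$, let $s(\lambda)$ be the parameter of the descendant of $v-(v\cdot\lambda)\one$. Writing $T_\lambda^\varepsilon=T_{\theta,\ell}$, put
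$$\Phi_\varepsilon(\lambda)=\bigl(s(\lambda),\,[B_{ww'}(\theta)^{-1}\ell]\bigr).$$

In the projective coordinate $\lambda'=B_{ww'}^{-1}\lambda$, the map $\Phi_0$ is a submersion over $Z$ with bounded derivative. Its fibres over $Z$ are segments which cross the simplex and meet $\cC$, so their lengths are bounded below. The change from $\lambda'$ to $\lambda$ has bounded distortion of measure, since $w$ is balanced. Hence $\Phi_0^{-1}(Z)$ fills a definite proportion of $C_w\cap\Delta$. Moreover $\Phi_\varepsilon\to\Phi_0$ in $C^1$ on compact sets. So the measure of the set of $\lambda\in\Phi_0^{-1}(Z)$ for which $\Phi_\varepsilon(\lambda)$ is not good tends to zero.

If $\Phi_\varepsilon(\lambda)$ is good and $\varepsilon$ is small, Lemmas \ref{Lind}, \ref{Lcurve} and \ref{Lprefix} give an equivariant curve for $T^\varepsilon_\lambda$, with $\mu\in C_w\cap\Delta$. It is pinned to a slide of the polygon of $T^\varepsilon_\lambda$. The sides of that polygon have ratios bounded independently of $\varepsilon$, so it can slide further by $\gtrsim1/\varepsilon$ times its diameter. Thus the curve lies in $X$, and it is an embedding with all the stated properties. Therefore $\chi=0$ on $\Phi_0^{-1}(Z)$.
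\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
Let $\theta=(0,-\alpha_1,\alpha_2,0)$. The isometries and the lines $L_1,L_2,L_3$ given by the degenerate polygon $-1,0,0,0,\rho$ are exactly the isometries and the discontinuity lines of $F$, with $R(z)=\rho-1-\bar z$. The vector $b(\theta)$ has signs $(-,+,+,-)$, and sliding this polygon upwards makes all its sides positive. So $F$ restricts to one of our maps $T_{\theta,\ell}$, with $X$ in the open half plane. Conversely, every positive $\ell\in\Pi_\theta$ slides down to a vector $(\ell_1,0,0,\ell_4)$ with $\ell_1,\ell_4>0$. The number $x=\ell_1/(\ell_1+\ell_4)=1/(1+\rho)$ is a projective coordinate for its class.

The vector $\theta$ is mixed and not monotone, so its direction lies in a compact subset of $\Theta$ depending on $\Lambda$. By Theorem \ref{Tgain} and compactness, $\theta^w\in\cU$ for some word $w$ in a finite list. Apply Theorem \ref{Tpos}(i), with $h$ proportional to $B_w^T(0,1,1,0)$, and Fubini's theorem. Then, as in the previous proof, for almost every small $\theta$ there is a set $G_\theta\subset(0,1)$ of positive measure with the following property. For $x\in G_\theta$ there is a $1/100$-flat embedding of a minimal $4$-IET into $F$, whose image lies in $X$ and contains no segment or arc.

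By \eqref{move}, the word consisting of $A_k$ and two moves $A_0$ fixes $\theta$, and so does its mirror image. The first of these words replaces $(\ell_1,0,0,\ell_4)$ by $(\ell_1-kd,0,0,(k+1)d-\ell_1)$, where $d=\ell_4-\ell_1$. So the induced map is a translated cone exchange with the same angles and a shorter baseline on the same horizontal line. Its parameter is
$$g(x)=\frac x{1-2x}\bmod1\quad\text{if }x<\tfrac12,\qquad g(x)=1-g(1-x)\quad\text{if }x>\tfrac12 .$$
The map $g$ has full branches, $g''/(g')^2$ is bounded, and $g$ is expanding except at the parabolic fixed points $0$ and $1$. By Thaler's theorem \cite{Th} it is conservative and ergodic for Lebesgue measure. So for almost every $x$ we have $g^n(x)\in G_\theta$ for infinitely many $n$, and the lengths of the induced baselines tend to zero.

Fix such an $n$, and the curve of the corresponding induced map. The letter $2$ occurs just once in the itineraries of that map, namely in the second, and the letter $3$ just once, in the third. So all partial sums of $\theta$ lie in $\{0,-\alpha_1,\alpha_2\}$, and Lemma \ref{Lprefix} applies for every $n$. Each piece of the extended curve is a horizontal translate of an arc of the induced curve. The extension therefore lies in the open half plane, and it is a non-trivial embedding into $F$. Its height is at most a constant, depending on $\theta$, times the length of the induced baseline. Hence these curves converge to the baseline. By Lemma \ref{Lprefix}, the closed region bounded by such a curve, the baseline, $L_0$ and $L_4$ is mapped into itself by $F$, and onto itself up to the boundaries of the atoms.
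\end{proof}

\end{document}
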